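\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[small]{titlesec}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}

\title{Interacting Two-Dimensional Time-Reversal-Invariant\\Topological Insulators in a Mobility Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

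\begin{document}
\maketitle

\begin{abstract}
We consider spinful lattice electrons in two dimensions with time-reversal invariant hopping, a random potential, and the Fermi energy in a mobility gap. We prove that the ground state stays localized under every sufficiently weak attractive Hubbard interaction, although there need be no spectral gap. The charge bound to a $\pi$-flux is then an integer. Its parity equals the $\ZZ_2$ Fredholm index of the free system, and also the parity of the charge displaced at an edge. For repulsive interactions we show that the localization theorem fails.
\end{abstract}

\section{Introduction}

Two-dimensional insulators with fermionic time-reversal symmetry carry a $\ZZ_2$ invariant \cite{KM,FK}. For independent electrons it is the parity of the kernel of a Fredholm operator \cite{AS,SB,KK}, and it agrees with an invariant of the edge. This was proved by Graf and Porta \cite{GP} for systems periodic along the edge, and by Fonseca, Shapiro, Sheta, Wang and Yamakawa \cite{FSSWY} for disordered systems with a spectral gap.

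Real samples depart from this setting in two ways. First, the Fermi energy typically lies among localized states. For independent electrons this \emph{mobility gap} regime is understood, both for the Hall effect \cite{BES,AG,EGS} and for the $\ZZ_2$ index, where Bols, Schenker and Shapiro \cite{BSS} proved the bulk-edge correspondence. Second, electrons interact. A spectral gap survives weak interactions \cite{Ha,DRSa}, and Bachmann, Bols and Rahnama \cite{BBR} constructed a many-body $\ZZ_2$ index for short-range entangled states, following the $\pi$-flux picture of \cite{QZ,RVL}.

To treat both effects together one must first show that an Anderson insulator at positive density survives interactions, at least in its ground state. Localization is known for a fixed number of particles \cite{AW}, in Hartree--Fock theory \cite{Du}, for the ground state of a quasi-periodic chain \cite{Ma} and of the Ising model in a random transverse field \cite{CKP}, and for spin chains under an assumption on level spacings \cite{Im}. We know of no such result in the literature for interacting electrons at positive density in a two-dimensional mobility gap, and of no construction of their $\ZZ_2$ index.

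Here we provide both, for the attractive Hubbard interaction. The only spectral assumption is the usual fractional moment bound for the free system. The obstacle to a multi-scale analysis is a Wegner estimate for the many-body gap. A random potential splits two levels whose densities differ, but it gives no control over levels with equal densities. Our main observation is that time reversal deals with the latter deterministically:
\begin{center}
\emph{a neutral excitation confined to $m$ sites costs at least $\exp(-\mathrm{poly}(m))$.}
\end{center}
The precise statement is Proposition~\ref{prop:PF}. It uses the cone of Kramers-paired Slater determinants. The underlying positivity is that of \cite{WZ}, and the cone was used in \cite{TRP} to extend Lieb's finite-volume uniqueness theorem \cite{Lieb}. What is new is a quantitative bound independent of the size of the system. We insert it into an induction on scales in the spirit of \cite{FS,vDK}, whose perturbative step is a KAM scheme like those of \cite{BHM,DRS}.

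We remark that our results concern ground states only and say nothing about many-body localization at positive temperature. The restriction on the sign of the interaction cannot simply be dropped, see Theorem~\ref{thm:rep}.

Section~\ref{sec:setting} contains the definitions and results. We prove localization in Section~\ref{sec:loc} and the equality of the indices in Section~\ref{sec:corr}. The appendix contains the locality estimates and the remaining proofs.

\section{Setting and main results}\label{sec:setting}

The sites are the elements $x$ of $\ZZ^2\times\{1,\dots,N\}$, and each carries a spin $\frac12$. Distances are $\ell^1$-distances in $\ZZ^2$, and $B(z,L)$ is the closed ball. Time reversal $\Theta$ is complex conjugation followed by $i\sigma_2$. A one-particle operator commutes with $\Theta$ iff its $2\times2$ blocks are quaternions, and we then call it \emph{quaternionic}.

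\paragraph{Insulators.} The Fermi energy is $0$. We assume:
\begin{itemize}
\item[(A1)] $h$ is self-adjoint, quaternionic, $\ZZ^2$-periodic and of finite range, and the graph $\{h_{xy}\ne0\}$ is connected.
\item[(A2)] The $v_x\in\mathbb R$ are i.i.d., with a bounded density and a finite exponential moment.
\item[(A3)] (Mobility gap \cite{AM}.) There are $e_0,s\in(0,1)$ and $c,C>0$ such that
\[\EE\|(h+v-E-i\eta)^{-1}_{xy}\|^s\le Ce^{-c|x-y|}\qquad(|E|\le e_0,\ \eta\neq0).\]
\end{itemize}
Below, $c,C>0$ depend only on $h$ and the law of $v$, and may change from line to line. The many-body Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_{x,y}c_x^*h_{xy}c_y+\sum_xv_xn_x+U\sum_xD_x,\qquad n_x=n_{x\uparrow}+n_{x\downarrow},\quad D_x=n_{x\uparrow}n_{x\downarrow}.
\end{equation}
All states are assumed even, that is, they vanish on odd operators.

\begin{defn}
A state $\omega$ is a \emph{ground state in $B$} iff $\omega(A^*[H,A])\ge0$ for all local $A$ supported in $B$. It is a \emph{ground state} iff this holds for all $B$.
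\end{defn}
The condition depends only on the terms of $H$ that touch $B$. It thus covers all boundary conditions outside $B$.

\paragraph{Flux insertion.} Fix $p\in(0,1)^2$ lying on no line through two lattice points. Let $h^\pi$ be $h$ with the signs reversed on all bonds that cross the horizontal half-line to the right of $p$, and let $H^\pi$ be \eqref{eq:H} with $h^\pi$ in place of $h$. In a ball not containing $p$, $h^\pi$ is gauge equivalent to $h$.

\paragraph{The bulk topological invariant.} Let $P=\chi_{(-\infty,0)}(h+v)$, let $\theta(x)\in(0,2\pi)$ be the angle of $x$ around $p$, and put
\[F=Pe^{i\theta}P+P^\perp,\qquad \ind_2F=\dim\ker F\bmod2 .\]
This is the free index of \cite{SB,KK,FSSWY}. For the interacting system, with ground states $\omega$ of $H$ and $\omega^\pi$ of $H^\pi$, we use the charge bound to the flux,
\begin{equation}
\cQ=\sum_x\big(\omega^\pi(n_x)-\omega(n_x)\big),\qquad \cN=\cQ\bmod2 .
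\end{equation}
For free systems, flux characterizations of the index appear in \cite{DS,LM}.

\paragraph{The edge topological invariant.} Restrict $H$ to $[-L,L]^2$. Within distance $\sqrt L$ of the boundary, add arbitrary self-adjoint quaternionic one-particle terms of range at most $\sqrt L$, and change $U$ to arbitrary values $U_x\le0$. Call the result $\hat H$, and define $\hat H^\pi$ by the sign rule above. By Lemma~\ref{lem:even} both have ground states of even particle number, and we choose any such $\hat\omega,\hat\omega^\pi$. The charge that the distant flux displaces at the edge is
\[\hat\cQ_L=\sum_{x\text{ within }2\sqrt L\text{ of the boundary}}\big(\hat\omega^\pi(n_x)-\hat\omega(n_x)\big).\]

\paragraph{Main results.}
\begin{thm}[Localization]\label{thm:loc}
Assume (A1)--(A3). There are $U_0,c>0$ such that the following holds for every $U\in[-U_0,0)$, both for $H$ and for $H^\pi$. Put $L_U=\log^2|U|$.
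\begin{itemize}
\item[(i)] Let $z\in\ZZ^2$ and $L\ge L_U$. With probability at least $1-e^{-c\log^2L}$, all ground states $\omega,\omega'$ in $B(z,L)$ satisfy
\[|\omega(A)-\omega'(A)|\le e^{-\sqrt L},\qquad|\omega(AA')-\omega(A)\omega(A')|\le e^{-\sqrt L}\]
for all $A,A'$ of norm $1$ supported in $B(z,L/2)$. In the second bound the supports are at distance at least $L/10$.
\item[(ii)] Almost surely the ground state on $\ZZ^2$ is unique. In particular it is invariant under time reversal and the $U(1)$ charge symmetry.
\item[(iii)] With probability tending to $1$ as $n\to\infty$, the ground state of $H$ on the torus of side $2n$ is simple and has even particle number.
\end{itemize}
\end{thm}

\begin{thm}[Index and bulk-edge correspondence]\label{thm:BEC}
Assume (A1)--(A3). If $U_0$ is small enough and $U\in[-U_0,0]$, then almost surely $\cQ$ converges absolutely and is an integer. Its parity is non-random, and
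\[\ind_2F=\cN=\hat\cN,\qquad\text{where }\hat\cN:=\lim_{L\to\infty}\hat\cQ_L\in\mathbb R/2\ZZ .\]
The limit is uniform in the choice of boundary terms and of $\hat\omega,\hat\omega^\pi$.
\end{thm}

\subsection{Discussion of consequences}

\paragraph{Absence of a gap.} A standard example is the Kane--Mele model with a weak Gaussian potential and the Fermi energy in the gap of $h$. Then (A3) follows from \cite{Ai}. (The rank-one formulas used there apply, since time reversal makes the diagonal blocks of the resolvent scalar.) The one-particle spectrum is all of $\mathbb R$. The interaction does not open a gap: a site with $2(h_{xx}+v_x)+U\approx0$, whose neighbors carry a large potential, accepts or releases a pair at arbitrarily small cost.

\paragraph{Edges are not localized.} If $\cN=1$, a flux at the center changes the density at some site near the edge by at least $cL^{-3/2}$. So the analog of Theorem~\ref{thm:loc}(i) fails at the edge, however strong the disorder and the attraction there.

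\paragraph{Repulsive interactions.} Repulsion creates local moments, as is familiar from doped semiconductors \cite{BL}. They are incompatible with Theorem~\ref{thm:loc}.

\begin{thm}\label{thm:rep}
Assume (A1), let $v_x$ be Gaussian and let $U>0$ be arbitrary. Then conclusions (i) (for all large $L$) and (iii) of Theorem~\ref{thm:loc} cannot both hold for $H$.
\end{thm}

\section{Localization proofs}\label{sec:loc}

Except in Lemma~\ref{lem:even} we work on a large torus $\TT=(\ZZ/2n\ZZ)^2$. The hopping is either $h$ or its version with two $\pi$-fluxes at distance $n$, joined by a cut. We write $H(w)$ for \eqref{eq:H} with potential $w$. No constant depends on $n$.

\subsection{Positivity and neutral excitations}

Let $\Gamma(g)=\bigoplus_k\wedge^kg$ denote second quantization. Let $\cP$ be the closed convex cone generated by the $\Gamma(g)$ with $g$ quaternionic, and write $A\succeq B$ for $A-B\in\cP$. This cone is closed under products. It contains $s^{n_x}$ for all real $s$, and hence $D_x=\lim_{s\to\infty}s^{-2}s^{n_x}$. By the Trotter formula, $e^{-tH}\in\cP$ when all couplings $U_x$ are non-positive. Recall that quaternionic matrices have non-negative complex determinant.

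\begin{lem}\label{lem:even}
On a finite set of sites, a Hubbard Hamiltonian with quaternionic one-particle part and all $U_x\le0$ has a ground state of even particle number.
\end{lem}
\begin{proof}
Let $\mathsf N=\sum n_x$. Since $\tr(-1)^{\mathsf N}\Gamma(g)=\det(1-g)\ge0$, we have $\tr(-1)^{\mathsf N}e^{-tH}\ge0$. Let $t\to\infty$.
\end{proof}

\begin{prop}\label{prop:PF}
Let $U=-u\in[-1,0)$ and $|w_x|\le\La$, with $\La\ge2$. Let $S_1,\dots,S_j$ be disjoint sets, each connected in the hopping graph, with $m$ sites in total. Suppose that the ground energy $E$ of $H=H(w)$ is attained in a sector of even particle number, and that the second eigenvalue in that sector is at most $E+\ve$, where $\ve\le(u/\La)^{Cm^4}$. Then this sector contains unit vectors $\psi_\pm$ of mean energy at most $E+2\ve$ such that
\[|\langle\psi_-,O\psi_+\rangle|\le\tfrac14\|O\|\]
for every $O$ supported in $\bigcup S_i$ that conserves the particle number in each $S_i$.
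\end{prop}

\begin{proof}
Subtract a constant so that $E=0$.

\emph{Step 1: the vectors.} Let $\Phi$ be a product of doubly occupied sites in the given sector, and let $\cK$ be the closure of $\cP\Phi$. This cone lies in the real Hilbert space of time-reversal invariant vectors. It is contained in its dual $\cK^*$, because $\langle\Gamma(g)\Phi,\Gamma(g')\Phi\rangle$ is a quaternionic determinant. It spans the sector over $\mathbb C$, because the quaternionic matrices are a real form of the complex ones. Applying $e^{-tH}$ to a suitable element and letting $t\to\infty$ gives a unit ground state $\psi_0\in\cK$.

Consider the unit circle through $\psi_0$ and a second real eigenvector of energy at most $\ve$. By Moreau's decomposition, each real vector is the difference of its projection onto $\cK$ and an orthogonal vector of $\cK^*$. That projection has norm $1$ at $\psi_0$ and norm $0$ at $-\psi_0$. So the circle contains a point $(\psi_+-\psi_-)/\sqrt2$ with orthonormal $\psi_+\in\cK$, $\psi_-\in\cK^*$.

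The functional $\beta(A)=\langle\psi_-,A\psi_+\rangle$ is non-negative on $\cP$, and
\[1-t\ve\le\tfrac12\langle\psi_+,e^{-tH}\psi_+\rangle+\tfrac12\langle\psi_-,e^{-tH}\psi_-\rangle-\beta(e^{-tH}).\]
Hence $\beta(e^{-tH})\le t\ve$ and, letting $t\to0$, $\langle\psi_\pm,H\psi_\pm\rangle\le2\ve$.

\emph{Step 2: moves.} Let $p_x$ project onto the site $x$, and put $X_x=(1-p_x)hp_x$. A \emph{move} is one of the matrices
\[d_x(s)=1+(s-1)p_x\quad(s=0,-1),\qquad 1-\lambda X_x\quad(c\le|\lambda|\le C).\]
We claim that for each move $g$ and small $\tau>0$ there is $T\in\cP$ with
\begin{equation}\label{eq:move}
e^{-3\tau H}\succeq cu^2\tau^5\,T,\qquad\|T\|\le C,\qquad\|(T-\Gamma(g))\phi\|\le C\tau(\|H\phi\|+\La\|\phi\|).
\end{equation}
We use the identity $2(b-1)^2D_x=b^{n_x}+(2-b)^{n_x}-2$.

For $g=1-\lambda X_x$ put $s=\lambda/\tau$ and $r_b=u/(4(b-1)^2)$. Applying the identity to half of $uD_x$ with $b=s$, and to the other half with $b=1/s$, gives
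\[H=H_1-r_ss^{n_x}-r_{1/s}s^{-n_x},\qquad e^{-tH_1}\in\cP,\qquad\|H_1-H\|\le C.\]
Every term in the Dyson series of $e^{-3\tau H}$ around $H_1$ lies in $\cP$. Let $T$ be the average of
\[e^{-(3\tau-t_1-t_2)H_1}\,s^{-n_x}e^{-t_2H_1}s^{n_x}\,e^{-t_1H_1}\qquad\text{over }t_1\in[0,\tau],\ t_2\in[\tau,\tau+\tau^2].\]
Then $e^{-3\tau H}\succeq r_sr_{1/s}\tau^3T$. The operator $J_x=d\Gamma(X_x)$ lowers $n_x$ by one, so
\[t_2\,s^{-n_x}H_1s^{n_x}=t_2H+\lambda J_x+O(\tau).\]
Since $e^{-\lambda J_x}=\Gamma(g)$ and $\|[H,e^{-\sigma J_x}]\|\le C\La$ for bounded $\sigma$, Duhamel's formula gives \eqref{eq:move}. For $g=d_x(s)$, use the identity once with $b=s$ and keep the first-order Dyson term.

Now let $g$ be a product of $r$ moves. We multiply the relations \eqref{eq:move} and telescope, applying the last estimate to the part of $\psi_+$ with energy at most $1$. The remaining part has norm at most $\sqrt{2\ve}$. This gives
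\begin{equation}\label{eq:b}
\beta(\Gamma(g))\le3r\tau\ve\,(cu^2\tau^5)^{-r}+C^r(\La\tau+\sqrt\ve).
\end{equation}

\emph{Step 3: real matrices.} Conjugating each site by a unit quaternion, we make $h_{yx}$ real on a spanning tree of each $S_i$. For a tree edge, with matrix unit $e_{yx}$,
\[(1-\lambda X_x)\,d_y(-1)\,(1+\lambda X_x)\,d_y(-1)=1-2\lambda h_{yx}e_{yx}.\]
So $1\pm e_{yx}$ is a product of four moves. Together with $d_x(0)$ and $d_x(-1)$, these give the transposition of $x$ and $y$, and the map $e_x\mapsto e_y$ that fixes the other basis vectors.

In the rest of the proof, $g$ is block diagonal with respect to the $S_i$ and is the identity elsewhere. If each of its columns is $\pm$ a basis vector, then $g$ is a product of $r\le Cm^2$ moves. Let $b_0$ be the resulting bound in \eqref{eq:b}.

\emph{Step 4: all operators.} As a function of one quaternionic column of $g$, $\beta(\Gamma(g))$ is a non-negative polynomial of degree at most two. Hence it is convex in that column. If the column is $e_yq$, the function has the form $f(q)=f_0+f_1(q)+f_2|q|^2$ with $f_1$ linear. For $|q|=1$, positivity gives
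\[f(q)\le f(q)+f(-q)=f(1)+f(-1).\]
Therefore $\beta(\Gamma(g))\le2^mb_0$ whenever all columns have $\ell^1$-norm at most $1$.

A complex block of norm at most $1$ is $g_1+ig_2$ with quaternionic $g_1,g_2$ of norm at most $1$. The polynomial $(s,t)\mapsto\beta(\Gamma(sg_1+tg_2))$ has degree at most $2m$, and is bounded by $2^mb_0$ for real $|s|,|t|\le1/2m$. By Lagrange interpolation it is at most $(Cm)^{4m}b_0$ at $(s,t)=(1,i)$.

Take for the block $z$ times a partial permutation that maps an occupation pattern $I'$ to $I$. The coefficient of $z^{|I|}$ in $\Gamma(g)$ is $\pm|I\rangle\langle I'|$. Every $O$ in the statement is a combination of at most $16^m$ such matrix units, with coefficients at most $\|O\|$. Thus $|\beta(O)|\le(Cm)^{4m}b_0\|O\|$. Choosing $\tau=\La^{-1}e^{-C'm^2}$ with $C'$ large completes the proof.
\end{proof}

\subsection{Frames}

We add auxiliary fermion modes, decoupled from the electrons, with a quadratic Hamiltonian fixed in Lemma~\ref{lem:init}. From now on $H$ includes that Hamiltonian, while $n_x$ and $\mathsf N$ count electrons only. The electronic and auxiliary modes are called \emph{bare}. They have annihilators $c_i$ and locations $x(i)\in\TT$. The parameter $\La$ is always large, and there are at most $\La$ modes per point. We ignore the rounding of lengths to integers.

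An \emph{arc} is an interval of $\ZZ/2n\ZZ$ of length less than $n$, or the whole circle, to which we assign length $n$. A \emph{rectangle} $R$ is a product of two arcs, and $|R|$ is the sum of their lengths. Every set lies in a smallest rectangle, its \emph{hull}, whose size is between the diameter of the set and three times that diameter. If $R\cap R'\ne\emptyset$, the hull of $R\cup R'$ has size at most $|R|+|R'|$.

\begin{defn}
A \emph{$\La$-frame} for $H$ consists of:
\begin{itemize}
\item odd operators $a_i$, the \emph{dressed} modes, which satisfy the canonical anticommutation relations and have a vacuum $\Omega$;
\item locations $f(i)\in\TT$ with $|f(i)-x(i)|\le\La^2$, and weights $\gamma_i\in[e^{-\La},1]$;
\item a decomposition $H=E+K$, $K=\sum_ZK_Z$, where $K_Z$ is even, self-adjoint and supported on the set $Z$ of dressed modes, and $K_Z=Q_ZK_ZQ_Z$.
\end{itemize}
Here $q_i=a_i^*a_i$ and $Q_Z=1-\prod_{i\in Z}(1-q_i)$. Write $M_Y=\sum_{i\in Y}\gamma_iq_i$, and let $s(Z)$ be the size of the hull of $f(Z)$. We require:
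\begin{itemize}
\item[(F1)] $K\ge\sum_i\gamma_iq_i$.
\item[(F2)] $\sum_{Z\ni i}\|K_Z\|(e^{s(Z)/\La}-1)\le\gamma_i/100$ and $\sum_{Z\ni i}\|K_Z\|\le e^\La$.
\item[(F3)] $c_i=\sum_{R\ni f(i)}O_R$, with $O_R$ odd and supported on the dressed modes in $R$, and $\sum_R\|O_R\|e^{|R|/\La}\le e^\La$.
\end{itemize}
\end{defn}

Thus $\Omega$ is the unique ground state, with gap at least $e^{-\La}$. Terms with $s(Z)=0$ cost nothing in the first part of (F2). We shall move all modes near a soft excitation to a single point, and this keeps decay rates independent of the small gap. Note that a $\La$-frame is a $\La'$-frame for every $\La'\ge\La$.

An \emph{interaction} is a sum $\Phi=\sum_R\Phi_R$ of even operators supported on the dressed modes in $R$. We put $\|\Phi\|_\kappa=\max_Re^{\kappa|R|}\|\Phi_R\|$. The next three lemmas are proved in the appendix.

\begin{lem}[First scale]\label{lem:init}
Let $L_0$ be large and $n\ge L_0^2$. There is a random set of sites $I_0$ such that the event $x\in I_0$ depends only on $v$ in $B(x,L_0)$ and has probability at most $e^{-\log^2L_0}$. For every $v$ there are a potential $v^\flat$ with $|v^\flat|\le L_0$ and $v^\flat=v$ off $I_0$, and an auxiliary system, such that $H(v^\flat)$ has an $L_0$-frame whenever $|U|\le e^{-L_0^2}$. The auxiliary hopping is bounded by $Ce^{-|x-y|/L_0}$.
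\end{lem}

\begin{lem}[Perturbation]\label{lem:KAM}
If $H$ has a $\La$-frame and $\Phi$ is a self-adjoint interaction with $\|\Phi\|_{1/2\La}\le e^{-20\La}$, then $H+\Phi$ has a $10\La$-frame.
\end{lem}

To \emph{replace} the state $\omega$ on a set $Y$ of dressed modes by $\sigma$ means to pass to $\sigma|_Y\otimes\omega|_{Y^c}$. A \emph{bare operation} couples bare modes to extra modes in an even state, by an even unitary.

\begin{lem}[Change of modes]\label{lem:modes}
Fix a $\La$-frame, a set $X\subset\TT$ and $t\ge\La^3$.
\begin{itemize}
\item[(a)] An operator $A$ on the dressed modes in $X$ is within $|X|e^{-t/2\La}\|A\|$ of an operator on the bare modes within distance $t$ of $X$, of no larger norm and of the same parity. The same holds with the roles of bare and dressed exchanged.
\item[(b)] A replacement on dressed modes in $X$ agrees with a bare operation within distance $t$ of $X$, up to an error $|X|^2e^{-t/3\La}$ in the state and in its energy $H(w)$, for any $|w|\le\La$.
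\end{itemize}
\end{lem}

For a set $Y$ of dressed modes and an even operator $A$, let $A^Y$ be the compression of $A$ to the vacuum outside $Y$, regarded as an operator on $Y$. By (F1), $K^Y\ge M_Y$. For a partition of the modes into sets $Y_j$,
\begin{equation}\label{eq:split}
K=\sum_jK^{Y_j}+\sum_{Z\text{ split}}\tilde K_Z,\qquad\pm\tilde K_Z\le2\|K_Z\|\sum_{i\in Z}q_i,
\end{equation}
where $Z$ is split if it lies in no single $Y_j$. For two parts we also have $\pm\tilde K_Z\le3\|K_Z\|Q_Z$.

\begin{lem}\label{lem:cut}
Let $\varphi(i)$ be an integer-valued $1$-Lipschitz function of $f(i)$, let $T\ge\La$, and put $m=\min(|\{\varphi>0\}|,|\{\varphi<T\}|)$. There are probability weights $w_1,\dots,w_T$ with
\[K-\sum_tw_tK^{\{\varphi<t\}}\ge\tfrac12M_{\{\varphi\ge T\}}-me^{-T/\La}.\]
\end{lem}
\begin{proof}
Put $\mu=e^{T/\La}-1$ and $w_t=(e^{t/\La}-e^{(t-1)/\La})/\mu$. Let $e_i=e^{\bar\varphi(i)/\La}-1$, where $\bar\varphi$ is $\varphi$ truncated to $[0,T]$. Average \eqref{eq:split} for the partitions $\{\varphi<t\}$, $\{\varphi\ge t\}$.

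The values $t\le\varphi(i)$ have total weight $e_i/\mu$. Those that split $Z$ have weight at most $(1+\min_Ze_i)(e^{s(Z)/\La}-1)/\mu$. A split $Z$ meets both $\{\varphi>0\}$ and $\{\varphi<T\}$. By (F2), the left side of the claim is therefore at least $\mu^{-1}\big(0.97\sum_ie_i\gamma_iq_i-0.03m\big)$.
\end{proof}

We use this in two ways. First, let $V$ be a potential bounded by $2\La$ and supported on a set $\cC$ of at most $\La^3$ sites, and put $d(i)=\dist(f(i),\cC)$. By (F3), $V$ is close to an operator on $\{d\le T\}$. Compressions do not lower the bottom of the spectrum. So the lemma with $\varphi=d-T$ gives
\begin{equation}\label{eq:conf}
H+V-\inf\sigma(H+V)\ge\tfrac12M_{\{d\ge2T\}}-e^{-T/2\La}\qquad(\La^3\le T\le\La^{50}).
\end{equation}

Second, let $H+V$, with $V$ as above or zero, have all potentials bounded by $\La$. Let $\omega$ be a ground state of its electronic part in a set $B$, tensored with the auxiliary ground state. Suppose $T\ge3\La^3$, and that $\{\varphi>0\}$ has at most $T^3$ modes and is at distance at least $T/2$ from $B^c\cup\cC$. Then
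\begin{equation}\label{eq:vac}
\omega\Big(\sum_{\varphi(i)\ge T}q_i\Big)\le e^{-T/10\La}.
\end{equation}
Indeed, a bare operation in $B$ cannot lower the energy of $\omega$. For the electrons this follows by applying the ground state inequality to its Kraus operators, and the auxiliary energy is already minimal. Replacing the state on $\{\varphi\ge t\}$ by the vacuum turns $K$ into $K^{\{\varphi<t\}}$ and hardly changes $V$. Lemma~\ref{lem:modes}(b), at distance $T/3$, thus bounds $\omega(K-K^{\{\varphi<t\}})$ from above, and Lemma~\ref{lem:cut} gives \eqref{eq:vac}.

\subsection{A single cluster}

Call a site $y$ \emph{$\La$-resonant} if the restriction of \eqref{eq:H} to $B(y,\La^{48})$, with the true potential $v$, has two states of energy at most $e^{-\La^2/2}$ above its ground energy whose expectations of $n_y$ differ by at least $e^{-\La}$. The following Wegner estimate uses concavity in the random field, as in \cite{AWe}.

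\begin{lem}\label{lem:wegner}
A site is $\La$-resonant with probability at most $e^{-\La^2/3}$.
\end{lem}
\begin{proof}
Put $\delta_1=e^{-\La^2/2}$ and $t=4\delta_1e^\La$. The ground energy $E(v_y)$ is concave, with slopes in $[0,2]$. At a resonance, using the two states as trial states gives
\[2E(v_y)-E(v_y+t)-E(v_y-t)\ge te^{-\La}-2\delta_1=2\delta_1 .\]
The left side is non-negative, and its integral over $v_y$ is at most $2t^2$. So the resonant values have Lebesgue measure at most $16\delta_1e^{2\La}$.
\end{proof}

In this subsection and the next, $H=H(w)$ has a $\La$-frame, $|w|\le\La$ and $e^{-\La^2}\le-U\le1$. Put $J=6000$.

\begin{defn}
A set of sites $\cC$ is an \emph{admissible cluster} iff
\begin{itemize}
\item it is covered by $J$ balls of radius $2\La$ and has diameter at most $2J\La^{47}$;
\item $|v|\le\La$ on $\cC$, and $w=v$ at all other sites within distance $\La^{47}$ of $\cC$;
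\item no site within distance $\La^6$ of $\cC$ is $\La$-resonant.
\end{itemize}
\end{defn}
We put $V_\cC=\sum_{x\in\cC}(v_x-w_x)n_x$ and $H_\cC=H+V_\cC$, with ground energy $E_\cC$. We also write $d_\cC(i)=\dist(f(i),\cC)$, $\delta=e^{-\La^2}$ and $\rho=\La^{46}$.

\begin{lem}\label{lem:transfer}
If $\dist(y,\cC)\le\La^6$, the expectations of $n_y$ in any two states with $H_\cC$-energy at most $E_\cC+\delta$ differ by at most $2e^{-\La}$.
\end{lem}
\begin{proof}
Let $\omega$ be a ground state of the Hamiltonian on $B(y,\La^{48})$. Extend it by the empty state and the auxiliary ground state. It is then a ground state of $H_\cC$ in the $\frac12\La^{47}$-neighborhood of $\cC$.

Let $\sigma$ have energy at most $E_\cC+\delta$. Consider the number of excitations in the shell $\{2\rho\le d_\cC\le4\rho\}$. Its mean is at most $e^{C\La}\delta$ in $\sigma$, by \eqref{eq:conf}. The same holds in $\omega$, by \eqref{eq:vac} with $\varphi=2\rho-|d_\cC-3\rho|$ and $T=\rho$. Hence it also holds in the state $\omega'$ obtained by replacing $\omega$ by $\sigma$ on $Y=\{d_\cC\le3\rho\}$.

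By \eqref{eq:split}, in all three states $H_\cC$ may be replaced by $H_\cC^Y+K^{Y^c}$, at a cost $e^{C\La}\delta$. Since $K^{Y^c}\ge0$ and $H_\cC^Y\ge E_\cC$,
\[\omega'(H_\cC)-\omega(H_\cC)\le\sigma(H_\cC^Y)-E_\cC+e^{C\La}\delta\le e^{C'\La}\delta .\]
By Lemma~\ref{lem:modes}(b), $\omega'$ is approximated by a bare operation inside the neighborhood, where the two Hamiltonians agree. The auxiliary energy cannot decrease. We obtain a state on $B(y,\La^{48})$ with excitation energy at most $e^{-\La^2/2}$, whose density at $y$ is within $e^{-\La}/2$ of $\sigma(n_y)$. As $y$ is not resonant, the claim follows.
\end{proof}

\begin{prop}\label{prop:gap}
The ground state of $H_\cC$ is simple, with gap at least $\ve:=e^{-\La^{43}}$.
\end{prop}
\begin{proof}
By merging balls, we cover the $\La^5$-neighborhood of $\cC$ by at most $J$ balls $B(z_j,r)$, with $\La^5\le r\le C\La^5$ and centers at least $100r$ apart. Write $\approx$ for equality up to $e^{-c\La^4}$ in norm. Let $\Pi$ project onto the dressed vacuum outside these balls. Let $P_*$ and $P_\delta$ be the spectral projections of $H_\cC-E_\cC$ on $[0,e^{-\La^3}]$ and $[0,\delta]$. By \eqref{eq:conf},
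\begin{equation}\label{eq:Pi}
\|(1-\Pi)P_*\|\le e^{-\La^3/3},\qquad\|(1-\Pi)P_\delta\|\le e^{-\La^2/3}.
\end{equation}

\emph{Step 1: the charge of each ball is frozen.} Since $\Omega$ is an eigenvector of $\mathsf N$, (F3) and Lemma~\ref{lem:FF} give
\[\mathsf N=\mathrm{const}+\sum_R\mathsf N_R,\qquad\mathsf N_R=Q_R\mathsf N_RQ_R,\qquad\|\mathsf N_R\|\le e^{C\La-|R|/2\La}.\]
Put $\nu_j=\sum_{R\subset B(z_j,5r)}\mathsf N_R$, and let $N_j$ be the number of electrons in $B(z_j,10r)$. For $f(i)\in B(z_j,4r)$ we have $[\nu_j,a_i]\approx[\mathsf N,a_i]\approx[N_j,a_i]$. By \eqref{eq:avg}, $T_j=N_j-\nu_j$ is therefore approximately supported in the annulus $4r\le|\cdot-z_j|\le11r$. This has two consequences.

First, by \eqref{eq:Pi}, the compression of $T_j$ to $\im P_\delta$ is nearly scalar. So is that of $N_j$, by Lemma~\ref{lem:transfer}. Hence $\|P_\delta(\nu_j-\lambda_j)P_\delta\|\le e^{-\La/2}$ for some $\lambda_j\in\mathbb R$.

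Second, $[H_\cC,\nu_j]=[H_\cC,N_j]-[H_\cC,T_j]$ is approximately supported away from all the balls, and has norm at most $e^{C\La}$. It approximately annihilates $\Omega$, because $K\Omega=\nu_j\Omega=0$ and $[V_\cC,\nu_j]\approx[V_\cC,N_j]=0$. Thus $[H_\cC,\nu_j]\Pi\approx0$, and $\|[H_\cC,\nu_j]P_*\|\le e^{-\La^3/4}$. The energies in $\im P_*$ and in $\ker P_\delta$ are separated by at least $\delta/2$, so $\|(1-P_\delta)\nu_jP_*\|\le2e^{-\La^3/4}/\delta$. Altogether
\begin{equation}\label{eq:frozen}
\|(\nu_j-\lambda_j)P_*\|\le2e^{-\La/2}.
\end{equation}

Up to a constant and a negligible tail, $\mathsf N-\sum_j\nu_j$ is bounded in absolute value by $e^{C\La}\sum q_i$, summed over the modes outside the balls. By \eqref{eq:conf} and \eqref{eq:frozen}, $\im P_*$ therefore lies in a single eigenspace of $\mathsf N$. The eigenvalue is even by Lemma~\ref{lem:even}.

\emph{Step 2: neutral excitations.} Suppose the gap is less than $\ve$. The auxiliary system has gap at least $e^{-\La}$, so the excitation is electronic. By (A1) there are connected sets $S_j$ with $B(z_j,2r)\subset S_j\subset B(z_j,3r)$. They have $m\le C\La^{10}$ sites in total, so $\ve\le(|U|/\La)^{Cm^4}$. Proposition~\ref{prop:PF} provides $\psi_\pm$, which we tensor with the auxiliary ground state. They lie in $\im P_*$ up to an error $\approx0$.

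By \eqref{eq:Pi}, the operator $|\Pi\psi_-\rangle\langle\Pi\psi_+|$, regarded as an even operator on the dressed modes in the balls, nearly maps $\psi_+$ to $\psi_-$. Lemma~\ref{lem:modes}(a) gives an even bare operator $O$ on $\bigcup B(z_j,2r)$ with $\|O\|\le1$ and $|\langle\psi_-,O\psi_+\rangle|\ge0.9$.

Put $O(\alpha)=e^{i\sum\alpha_jN_j}Oe^{-i\sum\alpha_jN_j}$. It has the same support as $O$, so it approximately commutes with each $T_j$. By \eqref{eq:frozen},
\[\partial_{\alpha_j}\langle\psi_-,O(\alpha)\psi_+\rangle\approx i\langle\psi_-,[\nu_j,O(\alpha)]\psi_+\rangle=O(e^{-\La/2}).\]
Average $O(\alpha)$ over all $\alpha_j\in[0,2\pi]$ and take its expectation in the auxiliary ground state. The result has norm at most $1$ and conserves the particle number in each $S_j$. Its matrix element between $\psi_-$ and $\psi_+$ has modulus at least $\frac12$. This contradicts Proposition~\ref{prop:PF}.
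\end{proof}

\subsection{Many clusters}

\begin{prop}\label{prop:step}
For any family of admissible clusters at mutual distances greater than $\La^{47}$, the Hamiltonian $H+\sum_\cC V_\cC$ has a $10\La^{44}$-frame.
\end{prop}
\begin{proof}
Write $\eta$ for quantities bounded by $e^{-c\La^{45}}$; they are much smaller than $\ve$. Put $Y_\cC=\{d_\cC<2\rho\}$ and $Y_\cC^+=\{d_\cC\le3\rho\}$.

\emph{The new modes.} By \eqref{eq:conf}, the ground state $\psi_\cC$ of $H_\cC$ is within $\eta$ of a unit vector with excitations only in $Y_\cC$. It has the parity of $\Omega$, by Lemma~\ref{lem:even}. So there is an even unitary $W_\cC$ on $Y_\cC$ with $\|W_\cC\Omega-\psi_\cC\|\le\eta$. Averaging \eqref{eq:conf} with the gap inequality of Proposition~\ref{prop:gap} gives
\begin{equation}\label{eq:one}
W_\cC^*(H_\cC-E_\cC)W_\cC\ge\tfrac14M_{Y_\cC^c}+\tfrac\ve2Q_{Y_\cC}-\eta .
\end{equation}
Let $W=\prod W_\cC$. The new dressed modes are $Wa_iW^*$. Expressing an operator $A$ in them is the same as expressing $W^*AW$ in the old ones, which is what we do.

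\emph{The new decomposition.} Let $V'_\cC$ be the part of $V_\cC$, expanded by (F3), that is supported in $\{d_\cC\le\rho\}$. Define
\[B_\cC=W_\cC^*\Big(E-E_\cC+V'_\cC+\sum_{Z\cap Y_\cC\ne\emptyset,\ Z\subset Y_\cC^+}K_Z\Big)W_\cC .\]
Up to $\eta$, the left side of \eqref{eq:one} is $B_\cC+\sum_{Z\cap Y_\cC=\emptyset}K_Z$, and it annihilates $W_\cC^*\psi_\cC$. Its product with the vacuum projection outside $Y_\cC^+$ has norm at most $e^{C\La}$. Hence $\|B_\cC\Omega\|\le\eta$. Put
\[K'=\sum_{Z\cap\bigcup Y_\cC=\emptyset}K_Z+\sum_\cC Q_{Y_\cC^+}B_\cC Q_{Y_\cC^+}.\]
Then $W^*(H+\sum V_\cC)W=\mathrm{const}+K'+\Phi$. The terms of $\Phi$ are the conjugated tails of $V_\cC$, the conjugated $K_Z$ that meet $Y_\cC$ and leave $Y_\cC^+$, and the differences $B_\cC-Q_{Y_\cC^+}B_\cC Q_{Y_\cC^+}$. For each cluster the norms of the first two kinds, weighted by $e^{s/2\La}$ with $s$ the size before conjugation, sum to at most $\eta$. The third has norm at most $\eta$.

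\emph{Property (F1).} For $3\rho<t\le4\rho$, apply \eqref{eq:split} to $K'$, with parts $X_\cC=\{d_\cC<t\}$ and their common complement $X_0$. Compressing \eqref{eq:one} gives
\[(K')^{X_\cC}\ge\tfrac14M_{X_\cC\setminus Y_\cC}+\tfrac\ve2Q_{Y_\cC}-\eta .\]
The left side annihilates the vacuum, so $\eta$ may be replaced by $\eta Q_{X_\cC}$ and absorbed. Similarly $(K')^{X_0}\ge M_{X_0}-\eta\sum_{X_0}q_i$.

A set $Z$ is split for at most $s(Z)$ values of $t$, and the split sets avoid all $Y_\cC$. After averaging over $t$, (F2) bounds the split terms by $(\La/\rho)M_{(\bigcup Y_\cC)^c}$. So $K'\ge\sum\gamma_i'q_i$, with
\[\gamma_i'=\gamma_i/8\quad\text{outside }\textstyle\bigcup Y_\cC,\qquad\gamma_i'=\ve/(4|Y_\cC|)\quad\text{in }Y_\cC .\]

\emph{The new locations.} Choose $g:\TT\to\TT$ with Lipschitz constant $C$, constant on the $3\rho$-neighborhood of each cluster, and equal to the identity at distance more than $\La^{47}/3$ from the clusters. (Interpolate linearly and round.) It moves points by at most $C\La^{47}$. Put $f'=g\circ f$ and $\La_1=\La^{44}$.

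Each $Y_\cC^+$ now has size zero. All other sizes grow at most by a factor $C$, even after conjugation by $W$. The only term of $K'$ that meets $Y_\cC$ is the one supported in $Y_\cC^+$. Since
\[e^{Cs/\La_1}-1\le(C\La/\La_1)(e^{s/\La}-1),\]
(F2) holds for $K',\gamma',\La_1$, and so does (F3). Moreover $\gamma_i'\ge e^{-\La_1}$ and $\|\Phi\|_{1/2\La_1}\le\eta\le e^{-20\La_1}$. Lemma~\ref{lem:KAM} completes the proof.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Define $L_0$ by $|U|=e^{-L_0^2}$, and put $L_{k+1}=L_k^{50}$. Take $I_0$ and $v^\flat$ from Lemma~\ref{lem:init}. Given $I_k$, split it into maximal sets connected by steps of length at most $L_k^{47}$. Remove each such set that
\begin{itemize}
\item has no $J+1$ points at mutual distances greater than $2L_k$,
\item has $|v|\le L_k$ at all its sites, and
\item has no $L_k$-resonant site within distance $L_k^6$.
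\end{itemize}
What remains is $I_{k+1}$.

Let $w_k$ equal $v^\flat$ on $I_k$ and $v$ elsewhere, so that $|w_k|\le L_k$. The removed sets are admissible clusters for $\La=L_k$ and $w=w_k$. By Proposition~\ref{prop:step} and induction, $H(w_k)$ has an $L_k$-frame as long as $L_k\le n$.

The event $x\in I_k$ depends only on $v$ in $B(x,L_k)$, again by induction. Let $p_k$ be its largest probability. If the set containing $x$ fails the first condition, then $B(x,L_k^{48})$ contains $J+1$ points of $I_k$ at mutual distances greater than $2L_k$. The corresponding events are independent. With (A2) and Lemma~\ref{lem:wegner} we get
\[p_{k+1}\le(CL_k^{96}p_k)^{J+1}+e^{-cL_k}.\]
Since $J=6000$ and $\log^2L_{k+1}=2500\log^2L_k$, it follows that $p_k\le e^{-\log^2L_k}$ for all $k$, provided $U_0$ is small.

Given $L\ge L_U=L_0^4$, choose $k$ with $L_k^4\le L<L_{k+1}^4$, and put $\La=L_k$. Embed $B(z,2L)$ in the torus with $n=5L$ and extend the potential independently. If the ball contains the flux, add a second one. Otherwise gauge the flux away. Outside an event of probability $CL^2p_k\le e^{-c\log^2L}$ we have $I_k=\emptyset$. Then $H(v)$ itself has a $\La$-frame. With Lemma~\ref{lem:even} this proves (iii).

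Let $\omega$ be a ground state in $B(z,L)$. Restrict it to $B(z,2L)$, and extend it by the empty state and the auxiliary ground state. Apply \eqref{eq:vac} with $\varphi(i)=0.9L-|f(i)-z|$ and $T=L/10$. It shows that on the dressed modes in $B(z,0.8L)$, $\omega$ is within $e^{-cL^{3/4}}$ of the vacuum. By Lemma~\ref{lem:modes}(a) with $t=L/30$, the operators $A,A'$ are within $e^{-cL^{3/4}}$ of dressed operators on disjoint subsets of that ball. The vacuum is a product state, so (i) follows.

Limits of finite-volume ground states are ground states, so (i) and the Borel--Cantelli lemma give (ii).
\end{proof}

Parts (i) and (ii) also hold for $U=0$ and all $L\ge C$. For this, use Lemma~\ref{lem:init} directly with $L_0=L^{1/4}$.

\section{Correspondence proofs}\label{sec:corr}

We use the following fact about the free system, proved in the appendix.

\begin{prop}\label{prop:free}
For $U=0$, almost surely $\cQ\in\ZZ$ and $\cQ\bmod2=\ind_2F$.
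\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:BEC}]
\emph{Convergence.} Put $\Delta_x=\omega^\pi(n_x)-\omega(n_x)$. In $B(x,|x|/2)$ the Hamiltonians $H$ and $H^\pi$ are gauge equivalent, and $n_x$ is gauge invariant. Theorem~\ref{thm:loc}(i) gives
\begin{equation}\label{eq:tail}
\EE|\Delta_x|\le Ce^{-c\log^2|x|}\qquad(|x|\ge2L_U),
\end{equation}
uniformly in $U$. For $U=0$ it holds for all large $|x|$. So $\cQ$ converges absolutely, almost surely.

\emph{Quantization.} Take two independent potentials $v^{(1)},v^{(2)}$ on $\ZZ^2$. On the torus with $n=5L$, paste their restrictions to $B(0,L)$ around the two flux positions, and fill in the rest independently. By Lemma~\ref{lem:even}, choose ground states of even particle number with and without the fluxes. Their total charges differ by an even integer.

We apply Theorem~\ref{thm:loc}(i) to the two balls, and to $B(x,L/4)$ for each $x$ at distance more than $L/2$ from both centers. With probability tending to $1$, the charge difference is
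\[\sum_{|x|\le L/2}\big(\Delta_x(v^{(1)})+\Delta_x(v^{(2)})\big)+o(1).\]
Hence $\cQ(v^{(1)})+\cQ(v^{(2)})\in2\ZZ$ almost surely. By independence, $\cQ\bmod2$ is almost surely a constant $\cN$, and $2\cN=0$ in $\mathbb R/2\ZZ$. So $\cQ$ is an integer.

\emph{Comparison with the free index.} Let $U\to0$, with $L_0$ as in the induction, $L=4L_U$ and $n=5L$. With probability tending to $1$ we have $I_0=\emptyset$. The free torus Hamiltonian then has gap at least $e^{-L_0}$, while the interaction has norm at most $CL^2e^{-L_0^2}$. So the free and the interacting ground states differ by at most $e^{-L_0^2/2}$. This holds with and without fluxes.

By Theorem~\ref{thm:loc}(i), on $B(0,L/2)$ these states are within $e^{-\sqrt L}$ of the infinite-volume ones. With \eqref{eq:tail}, $\cQ$ converges in probability to its value at $U=0$. The parities are non-random, so they agree for all small $|U|$. Proposition~\ref{prop:free} gives $\cN=\ind_2F$.

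\emph{The edge.} Let $x$ be at distance more than $2\sqrt L$ from the boundary. Then $\hat\omega$ and $\hat\omega^\pi$ are ground states of $H$ and $H^\pi$ in $B(x,\sqrt L/2)$. By Theorem~\ref{thm:loc}(i) and the Borel--Cantelli lemma, almost surely for all large $L$, their densities at all such $x$ are within $e^{-cL^{1/4}}$ of those of $\omega$ and $\omega^\pi$. The exceptional events do not involve the boundary terms. Both particle numbers are even, so $\hat\cQ_L+\cQ$ is within $o(1)$ of $2\ZZ$. Thus $\hat\cN=\cN$.
\end{proof}

\section{Appendix}

\subsection{Locality properties}

Let $m$ be a Majorana operator of a mode, and $u_m$ its product with the fermion parity. Conjugation by $u_m$ changes the sign of $m$ and fixes the other Majorana operators of the same system of modes. Averaging over these conjugations for the modes outside a set $Y$ gives a contractive projection $\mathsf E_Y$ onto the operators on $Y$. It satisfies
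\begin{equation}\label{eq:avg}
\|A-\mathsf E_YA\|\le\sum_{m\text{ outside }Y}\|[A,m]_\pm\|,
\end{equation}
where the commutator is graded. This holds for bare and for dressed modes.

\begin{proof}[Proof of Lemma~\ref{lem:modes}]
(a) Let $A$ be dressed. By (F3), its graded commutator with a bare Majorana operator at distance $d$ from $X$ is at most $4e^{2\La-d/\La}\|A\|$. So \eqref{eq:avg} gives the claim, even with $e^{-0.9t/\La}$. In particular, a dressed Majorana operator at distance $d$ from $X$ is within $e^{-0.9(d-1)/\La}$ of an odd bare operator supported off $X$. This bounds its graded commutator with any bare operator on $X$, and \eqref{eq:avg} gives the converse.

(b) Add modes $b_i$, $i\in Y$, in the state $\sigma$. The replacement is implemented by the swap
\[S=\exp\Big(\frac\pi2\sum_{i\in Y}(a_i^*b_i-b_i^*a_i)\Big).\]
Substituting for each $a_i$ its bare approximation gives an even unitary $S'$ with $\|S-S'\|\le C\La|X|e^{-t/2\La}$. This controls the state, and the terms of $H(w)$ that come within $2t$ of $X$. The other terms commute with $S'$. Their commutators with $S$ are summably small by (F3).
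\end{proof}

In the next lemmas we use that the number of subrectangles of $R$, and the number of rectangles of size $|R|$ through a point, are polynomial in $|R|$. A polynomial factor can be absorbed by lowering $\kappa$ to $\kappa-\zeta$, at a cost $\zeta^{-C}$ for small $\zeta$. In particular,
\begin{equation}\label{eq:comm}
\|[\Phi,\Psi]\|_{\kappa-\zeta}\le\zeta^{-C}\|\Phi\|_\kappa\|\Psi\|_\kappa .
\end{equation}
Let $\xi$ be an even vector with excitations only in $R$. We write $|\xi\rangle\langle\Omega|_R$ for the corresponding rank-one operator on the modes in $R$. Its norm is $\|\xi\|$.

\begin{lem}\label{lem:FF}
If $\Phi$ is a self-adjoint interaction and $\Omega$ is an eigenvector of it, then $\Phi=\mathrm{const}+\sum_R\Phi_R'$ with $\Phi'_R=Q_R\Phi'_RQ_R$ and $\|\Phi'\|_{\kappa-\zeta}\le\zeta^{-C}\|\Phi\|_\kappa$.
\end{lem}
\begin{proof}
We may take each $\Phi_R$ self-adjoint, with vacuum expectation zero. Decompose $\Phi_R\Omega=\sum_{R'\subset R}\xi_{R,R'}$ according to the hull $R'$ of the excited modes. Put
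\[\Phi'_R=\Phi_R-\sum_{R'}\big(|\xi_{R,R'}\rangle\langle\Omega|_{R'}+\mathrm{h.c.}\big).\]
It annihilates $\Omega$. The subtracted terms add up to zero, since $\sum_R\xi_{R,R'}=0$ for each $R'$.
\end{proof}

\begin{lem}\label{lem:flow}
Let $S$ be an anti-self-adjoint interaction with $\|S\|_{\kappa+\zeta}\le\zeta^C$, and let $O$ be supported in $R_0$. For $0\le t\le1$ we have $e^{-tS}Oe^{tS}=\sum_{R\supset R_0}O_R(t)$, with
\[\sum_R\|O_R(t)\|e^{(\kappa-\zeta)|R|}\le e^\zeta e^{\kappa|R_0|}\|O\|.\]
\end{lem}
\begin{proof}
Define $O_R(t)$ by distributing the terms of $\frac{d}{dt}O=[O,S]$ as follows. The commutators of $O_R$ with the terms inside $R$ stay in $O_R$; they generate a norm-preserving flow. A commutator $[O_R,S_{R'}]$ with $R'\not\subset R$ is assigned to the hull of $R\cup R'$.

If such a commutator is non-zero, $R'$ contains a boundary point of $R$. In two dimensions there are at most $C(|R|+1)$ of these. Hence $2\sum_{R'}\|S_{R'}\|e^{\kappa|R'|}\le\zeta(|R|+1)$, summed over these $R'$. So the logarithmic derivative of $\sum_R\|O_R(t)\|e^{(\kappa-t\zeta)|R|}$ is at most $\zeta$.
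\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:KAM}]
Grouping the terms by hulls, (F2) gives $\|K\|_{1/2\La}\le e^{2\La}$. We describe one Newton step at a rate $\kappa\le1/2\La$. It only needs (F1), and (F2) at rate $\kappa$, up to a factor $2$.

Let $\xi\perp\Omega$ have excitations only in $R_0$. For a configuration $X$ of excited modes, let $\Xi(X)$ be the size of the hull of $R_0\cup f(X)$. The term $K_Z$ connects only configurations that both meet $Z$ and agree outside $Z$. So it changes $\Xi$ by at most $s(Z)$. Bernstein's inequality for the function $t\mapsto e^{it\Xi}K_Ze^{-it\Xi}$ gives
\[\|e^{\kappa\Xi}K_Ze^{-\kappa\Xi}-K_Z\|\le(e^{\kappa s(Z)}-1)\|K_Z\|.\]
This difference is unchanged by multiplication with $Q_Z$ on either side. By (F1) and (F2), $\operatorname{Re}e^{\kappa\Xi}Ke^{-\kappa\Xi}\ge e^{-\La}/4$ on $\Omega^\perp$. Decomposing according to the hull, we obtain
\[K^{-1}\xi=\sum_{R\supset R_0}\phi_R,\qquad\|\phi_R\|\le4e^\La e^{-\kappa(|R|-|R_0|)}\|\xi\|.\]

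Apply this to $\xi=Q_{R_0}\Phi_{R_0}\Omega$ for every $R_0$, and let $S$ be the sum of all the terms $-|\phi_R\rangle\langle\Omega|_R+|\Omega\rangle\langle\phi_R|_R$. Then $\|S\|_{\kappa-\zeta}\le\zeta^{-C}e^\La\|\Phi\|_\kappa$, and $\Omega$ is an eigenvector of $\Phi+[K,S]$. Moreover
\[e^{-S}(K+\Phi)e^S=K+(\Phi+[K,S])+\int_0^1e^{-tS}\big[\Phi+(1-t)[K,S],S\big]e^{tS}\,dt .\]
By Lemma~\ref{lem:FF} we absorb the middle term into $E+K$. The added terms have norm at most $\zeta^{-C}e^{3\La}\|\Phi\|_\kappa$ at rate $\kappa-3\zeta$. By \eqref{eq:comm} and Lemma~\ref{lem:flow}, the integral is a new perturbation $\Phi_+$ with
\[\|\Phi_+\|_{\kappa-8\zeta}\le\zeta^{-C}e^{4\La}\|\Phi\|_\kappa^2 .\]

We iterate, starting at $\kappa=1/2\La$ and using $\zeta=1/(100\La j^2)$ in step $j$. The rate stays above $1/4\La$, and the perturbations tend to zero superexponentially. The terms added to $K$ contribute at most $e^{-10\La}$ in total to the sums in (F2). This is much less than any $\gamma_i$, so the iteration continues. In the limit, (F1) holds with weights $\gamma_i/2$, and (F2) holds with these weights at rate $1/10\La$. Lemma~\ref{lem:flow} gives (F3) for the conjugated modes.
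\end{proof}

\subsection{The first scale}

\begin{proof}[Proof of Lemma~\ref{lem:init}]
Put $\ell=L_0^{1/10}$, $\delta_j=2^{-j}e_0$ and $\mathcal E=\{0\}\cup\{\pm\delta_j:0\le j\le\lceil2\sqrt\ell\rceil\}$.

\emph{Local events.} For each $x$ choose $r_x\in\{\ell/4,\ell/2\}$ such that the sphere of radius $r_x$ around $x$ is at distance at least $\ell/8$ from the fluxes. Let $k_B$ be the one-particle Hamiltonian restricted to $B=B(x,\ell)$. Let $\mathcal G_x$ be the event that $|v|\le\ell$ on $B$ and
\[\dist(\mathcal E,\sigma(k_B))\ge e^{-\sqrt\ell},\qquad\|(k_B-E-i\eta)^{-1}_{yx}\|\le\ell^{-3},\]
for all $E\in\mathcal E$, $|\eta|\le1$, and $y$ within the hopping range of that sphere.

The first bound fails with probability at most $C\ell^3e^{-\sqrt\ell}$, by the one-particle Wegner estimate. For the second, note that $B(y,\ell/10)$ contains neither $x$ nor a flux. The geometric resolvent identity in that ball bounds the matrix element by $Ce^{\sqrt\ell}$ times a sum of elements of the infinite-volume resolvent at distance about $\ell/10$. By (A3), for fixed $\eta\ne0$ it is at most $e^{-c\ell}$ outside an event of probability $e^{-c\ell}$. A net of values $\eta$ with spacing $e^{-3\sqrt\ell}$ suffices. So $\mathcal G_x$ fails with probability at most $\pi_0=e^{-\sqrt\ell/2}$.

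\emph{Repairing the potential.} We use the Lov\'asz local lemma \cite{EL}: events of probability at most $q$, each independent of all but $d$ of the others, can be avoided simultaneously if $eq(d+1)\le1$. The conditioning device is in the spirit of \cite{Beck}.

Partition $\TT$ into blocks with sides between $\ell$ and $2\ell$. Each $B(x,\ell)$ meets at most $16$ blocks. Call $x$ \emph{dangerous} if, given the values of $v$ on some subfamily of these blocks, $\mathcal G_x$ fails with conditional probability more than $\sqrt{\pi_0}$. This has probability at most $2^{16}\sqrt{\pi_0}$. Let $I_0$ be the union of the blocks that meet $B(x,\ell)$ for some dangerous $x$. It has the stated properties.

If $v$ is resampled on $I_0$, every $\mathcal G_x$ fails with probability at most $\sqrt{\pi_0}$ and depends on at most $C\ell^2$ of the others. So there is $v^\flat$, equal to $v$ off $I_0$, for which all $\mathcal G_x$ hold.

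\emph{Spectral windows.} Let $k$ be the one-particle Hamiltonian on $\TT$ with potential $v^\flat$, and let $z=E+i\eta$ be as above. Cutting off the $x$-th column of $(k_B-z)^{-1}$ at radius $r_x$ gives a right inverse of $k-z$, up to an error of range $\ell$ and $\ell^1$-norm $C\ell^{-2}$. A Neumann series yields
\[\sum_y\|(k-z)^{-1}_{yx}\|e^{|x-y|/\ell}\le e^{1.1\sqrt\ell}.\]
In particular $k$ has no spectrum at $\mathcal E$ or between $\pm\min_j\delta_j$.

Enumerate the remaining components of $\mathbb R\setminus\mathcal E$ by $\alpha$ in a cyclic group, of order at most $C\sqrt\ell$. Let $\Pi_\alpha$ be their spectral projections, $d_\alpha$ their distances from $0$, and $\epsilon_\alpha$ their signs. We integrate the resolvent over rectangular contours, using the Combes--Thomas bound where the contour is at distance at least $1$ from the spectrum. This bounds the kernels of $\Pi_\alpha$ and $k\Pi_\alpha$ by $e^{2\sqrt\ell-|x-y|/\ell}$. Also $\|k\Pi_\alpha\|\le C\ell d_\alpha$. Hence
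\[k_\alpha:=|k|\Pi_\alpha+d_\alpha(1-\Pi_\alpha)\ge d_\alpha,\qquad\|(k_\alpha)_{xy}\|\le C\ell d_\alpha e^{-|x-y|/\ell^2},\]
and $\|(\Pi_\alpha)_{xy}\|\le Ce^{-|x-y|/\ell^2}$.

\emph{The frame.} We use a many-layer version of the doubling in \cite{Ha}. Take one copy of the one-particle space for each $\alpha$, and let $\mathsf S$ shift these layers cyclically. Then $\mathsf W=\sum_\alpha\Pi_\alpha\otimes\mathsf S^\alpha$ is unitary.

The operator $\mathsf W^*(\bigoplus_\alpha\epsilon_\alpha k_\alpha)\mathsf W$ preserves each layer. It equals $k$ on layer $0$, which we identify with the electrons. On layer $\alpha'\ne0$ it equals $\sum_\alpha\epsilon_{\alpha+\alpha'}d_{\alpha+\alpha'}\Pi_\alpha$. These layers form the auxiliary system.

The dressed modes are the images of the position basis under $\mathsf W^*$, with a particle-hole transformation on the layers where $\epsilon_\alpha=-1$. At $U=0$, $K$ is then the second quantization of $k_\alpha$ or its transpose on layer $\alpha$. Take $f(i)=x(i)$, and $\gamma_i=d_\alpha$ on layer $\alpha$. With $\La=\ell^9$, the first sum in (F2) is at most $C\ell^7d_\alpha/\La$. So this is an $\ell^9$-frame.

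By (F3), the Hubbard term has interaction norm at most $|U|e^{5\ell^9}$. Lemma~\ref{lem:KAM} gives a $10\ell^9$-frame, and hence an $L_0$-frame.
\end{proof}

\subsection{Equivalence with the Fredholm index}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Let $P^\pi=\chi_{(-\infty,0)}(h^\pi+v)$, $G=e^{i\theta/2}$ and $P'=GP^\pi G^*$. The ground states at $U=0$ are the quasi-free states of $P$ and $P^\pi$. By Theorem~\ref{thm:loc}(i) for $U=0$, all moments of $\|P_{xy}\|$ and $\|P'_{xy}\|$ decay faster than any power of $|x-y|$. For $|x-y|\le|x|/8$, gauge equivalence gives
\[P'_{xy}=e^{i\theta_{xy}/2}P_{xy}+\text{error}.\]
Here $\theta_{xy}=O(|x-y|/|x|)$ is the signed angle between $x$ and $y$ as seen from $p$. All moments of the error decay faster than any power of $|x|$.

Put $A=P'-P$. The bound $\|A\|_3\le C\sum_b(\sum_x\|A_{x+b,x}\|^3)^{1/3}$ of \cite{AG} shows that $A^3$ is almost surely trace class. By \cite{ASS}, $P'P:\im P\to\im P'$ is then Fredholm, with index $\pm\tr A^3$.

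\emph{The charge is the index.} With $B=1-P-P'$ we have $A^2+B^2=1$ and $AB=-BA$. For a real function $\chi$ of finite support it follows that
\[2\tr\chi(A-A^3)=\tr[\chi,B]BA .\]
Let $\chi$ be $1$ on $B(0,R)$ and $0$ outside $B(0,2R)$, with Lipschitz constant $1/R$. Up to a negligible expected error, only sites at distance of order $R$ from the origin contribute on the right. Replacing $B$ by $1-2P$, and $A_{xy}$ by $\frac i2\theta_{xy}P_{xy}$, causes an expected error $O(R^2\cdot R^{-1}\cdot R^{-2})$.

What remains is purely imaginary, because the trace of a quaternion is real. The left side is real, so it tends to zero. Hence $\cQ=\sum_x\tr A_{xx}=\tr A^3$.

\emph{The parity.} The operator $T=P^\pi G^*P:\im P\to\im P^\pi$ has index $\pm\cQ$. The bilinear form $\langle\Theta\phi,\psi\rangle$ is skew and non-degenerate on $\im P^\pi$. Its restriction to a closed subspace of finite codimension $j$ has a radical of dimension $j$ modulo $2$. So the radical of its pull-back by $T$ has dimension $\ind T$ modulo $2$.

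That pull-back is $\langle\Theta\phi,G^*P^\pi G^*\psi\rangle$. Its radical is the kernel of $F'=PG^*P^\pi G^*P+P^\perp$. Both $F'$ and $F^*$ satisfy $\Theta X^*\Theta^{-1}=X$, and $F'-F^*=Pe^{-i\theta}AP$ is compact. Among Fredholm operators with this symmetry, the parity of the kernel is invariant under compact perturbations \cite{AS,SB,FSSWY}. Since also $\dim\ker F=\dim\ker F^*$, the claim follows.
\end{proof}

\subsection{Repulsive interactions}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
Assume (i) and (iii). Then the ground state $\omega_v$ is almost surely unique, and it is the limit of torus ground states. Let $v'$ be $v$ with the value at one site $o$ resampled, and put $\Delta_x=\omega_v(n_x)-\omega_{v'}(n_x)$. Comparing particle numbers on large tori, as in Section~\ref{sec:corr}, gives $\sum_x\Delta_x\in2\ZZ$ almost surely.

By Fubini's theorem, all this remains true when we fix $v_o$, $v_o'$ and the potentials at the neighbors $y$ of $o$, at Lebesgue almost any values. Choose a sequence of such values with
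\[h_{oo}+v_o\to-U/2,\qquad h_{oo}+v_o'\to1,\qquad M:=\min_yv_y\to\infty .\]

Emptying a neighbor cannot lower the energy of a ground state, so $\langle n_y\rangle\le C/M$. The hopping terms at $o$ then have expectation $O(M^{-1/2})$, whatever the state at $o$ is replaced by. So $o$ tends to be singly occupied for $v$ and empty for $v'$. Thus $\Delta_o\to1$ and $\Delta_y\to0$.

Fix any other site $x$. Removing the bonds at $o$ changes torus ground energies by $O(M^{-1/2})$, uniformly in the volume. So the ground energies for $v$ and $v'$, as functions of $v_x$, differ by a constant up to $O(M^{-1/2})$. They are concave with slopes in $[0,2]$. Comparing difference quotients with step $M^{-1/4}$ shows that their derivatives differ by $O(M^{-1/4})$ in the Gaussian $L^1$-norm. These derivatives are the densities at $x$, so $\EE|\Delta_x|\to0$.

Finally, for large $|x|$, (i) applied to $B(x,|x|/2)$ gives $\EE|\Delta_x|\le Ce^{-c\log^2|x|}$, uniformly along the sequence. Hence $\sum_x\Delta_x\to1$ in $L^1$. This is impossible for random variables with values in $2\ZZ$.
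\end{proof}

\end{document}
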